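\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\vac}{\mathrm{vac}}

\title{A tensor network state with finite bond dimension\\ in a chiral invertible phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a projected entangled pair state on the square lattice that has finite bond dimension, has correlations decaying faster than any exponential, and lies in the invertible phase of a Chern insulator. It is the unique gapped ground state of a Hamiltonian whose interactions decay equally fast. Thus chirality does not force a tensor network state to have an infinite correlation length. The tensors are neither Gaussian nor translation invariant.
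\end{abstract}

\section{Introduction}

Two-dimensional invertible phases have no anyons, but they can be non-trivial because of the chiral central charge $c_-$ \cite{kitaev}. The indices of \cite{sopenko,sopenko2} make this precise. For example, they show that no local evolution, however strongly interacting, turns a Chern insulator with Chern number one into a product state. A basic question about $c_-$ is what else it forbids, and in particular whether a chiral state can be described exactly by a finite amount of entanglement per unit length.

The standard form of such a description is a projected entangled pair state (PEPS) with finite bond dimension \cite{review}. Chiral PEPS are known, but they do not have the correlations of a gapped state. For translation-invariant Gaussian tensors this is unavoidable, by the theorem of Dubail and Read \cite{dubailread} (see also \cite{wahl,read}). Interacting examples also show long-range tails \cite{yang,poilblanc,hasik}, and it has been widely conjectured that a chiral PEPS always has an infinite correlation length. Approximation theorems do not decide the question. They either let the bond dimension grow with the size of the system \cite{swingle,ciractrivedi}, or control local expectation values but not the phase \cite{huang}. Chiral states with strictly finite-range correlations were recently constructed in \cite{jst}, but with infinite-dimensional sites.

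In this note we show that the conjecture is false for general PEPS. We construct a state in the phase of a Chern insulator whose physical dimension and bond dimension are bounded independently of the size of the system, and whose correlations decay as $\exp(-c\,r^{6/5})$. The precise statement is Theorem \ref{thm:main}.

Our tensors depend on the site in an aperiodic way, and the gapped Hamiltonian has rapidly decaying rather than finite-range interactions. We do not settle the conjecture for translation-invariant PEPS or for Hamiltonians of strictly finite range.

\subsection{Main idea}

A Chern insulator is in the same phase as a dilated copy of itself, so it can be built one scale at a time \cite{vidal,swingle}. Consider the step that passes from lattice spacing $2L$ to spacing $L$. An error made in this step has a range of order $L$. We are not trying to reproduce a prescribed state, so we can tolerate the error as long as it is much smaller than $e^{-L}$. It then only deforms the state within its phase, and the correlations still decay fast.

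On the other hand, a square of side $L$ in a PEPS has room for about $L$ wires and $L^2$ tensors. As in the embedding of hierarchical networks in \cite{barthel}, all scales can share one lattice if the scale $L$ uses only a fraction $L^{-\delta}$ of the rows and columns, for some $\delta>0$.

For a Gaussian truncation these requirements are in conflict. In the model we use, an accuracy $\exp(-L^{6/5})$ needs about $L^{4/3}$ fermionic modes per square, which is more than the available wires. However, to the same accuracy, at most about $L^{12/19}$ of these modes are excited. We therefore send along the wires only the list of excited modes. It remains to perform the gates directly on such lists, by exactly unitary operators that fit into an area much smaller than $L^2$. An optimal algorithm for Hamiltonian simulation \cite{lowchuang,gslw} does this with a small margin.

\subsection{Organization of the paper}

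In Section \ref{sec:gen} we give the definitions, state the theorem and collect two facts about loop groups. In Section \ref{sec:model} we describe a strictly local Chern insulator with infinite-dimensional sites, for which the change of scale is an exact circuit. In Section \ref{sec:state} we truncate this circuit and determine the correlations and the phase of the resulting state. In Section \ref{sec:network} we show that this state is a PEPS.

\section{Generalities}\label{sec:gen}

Throughout, $C$ and $c$ denote positive constants that may change from line to line. They never depend on the size of the system or on the scale.

\subsection{Lattice systems and tensor networks}

We work on square tori. Each site carries complex fermionic modes and qubits, and tensor products are $\ZZ/2$-graded. A \emph{PEPS of bond dimension $D$} is a vector obtained by contracting even tensors, one at each site, along graded spaces of dimension at most $D$ attached to the edges \cite{kraus}. Its Schmidt rank across the boundary of any region $X$ is at most $D^{|\partial X|}$.

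By a \emph{network} we mean a collection of even tensors of bounded size, placed at sites and joined by wires that follow lattice paths. Each wire carries a qubit or a fermionic mode, and wires may cross. A network has \emph{bounded load} if each site carries a bounded number of tensors and each edge a bounded number of wires. Merging the tensors at each site turns such a network into a PEPS with bounded bond dimension.

\begin{definition}
An operator is \emph{$f$-localized} at a site $x$ if its norm is at most $f(0)$ and, for every $r\ge0$, it is within $f(r)$ of an even operator supported within distance $r$ of $x$.
\end{definition}

\begin{theorem}\label{thm:main}
There are constants $\ell,D,C,c$ and a translation-invariant free fermionic state $\Phi$, with an exponentially decaying two-point function and Chern number $\pm1$, such that the following holds. On every torus of side $\ell\,2^K$ there are a system with at most $C$ modes and qubits per site and a unit vector $\psi$ with these properties.
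\begin{enumerate}
\item[(a)] $\psi$ is a PEPS of bond dimension $D$.
\item[(b)] For operators $A,B$ supported in sets $X,Y$ at distance $r$,
\[
|\langle AB\rangle_\psi-\langle A\rangle_\psi\langle B\rangle_\psi|\le C\,(|X|+|Y|)\,\|A\|\,\|B\|\,e^{-c\,r^{6/5}} .
\]
\item[(c)] $\psi$ is the unique ground state, with gap at least $1$, of a Hamiltonian $\sum_x h_x$. Here $0\le h_x\le1$, $h_x\psi=0$, and $h_x$ is $Ce^{-c\,r^{6/5}}$-localized at $x$.
\item[(d)] $\psi$ is obtained from the stack of $\Phi$ and a product state by evolution for unit time with a time-dependent Hamiltonian whose term at $x$ is $Ce^{-cr}$-localized at $x$.
\end{enumerate}
As $K\to\infty$, the states $\psi$ converge to a pure state on $\ZZ^2$ in the invertible phase of $\Phi$.
\end{theorem}

Evolutions as in (d) preserve the phases of \cite{sopenko}, by the factorization in \cite{naaijkens}. The fermionic parity index of $\Phi$ computed in \cite[Section 4.2]{sopenko} is $e^{\pm2\pi i/8}$. The limiting state therefore has the same index, and its phase is non-trivial. Stacking and reflection give the theorem for every Chern number.

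\subsection{Loops and Fock spaces}\label{ssec:loops}

Fix $a=9/10$. A \emph{species} is a family of fermionic modes $c_p$, $p\in\ZZ+\frac12$, which we regard as Fourier modes on a circle. In the vacuum $\Omega$ the modes with $p<0$ are filled. The Fock space of a species has a basis $|S\rangle$, where $S$ is the finite set of modes whose occupation differs from that in the vacuum. We define the \emph{weight} and the truncated space
\[
W(S)=\sum_{p\in S}\lceil |p|^a\rceil,\qquad R_E=\mathrm{span}\{|S\rangle: W(S)\le E\}.
\]
If $W(S)\le E$, then
\begin{equation}\label{eq:sizes}
|p|\le N(E):=E^{10/9}\ \text{ for all }p\in S,\qquad |S|\le n(E):=\lceil CE^{10/19}\rceil .
\end{equation}
The second bound holds because $n$ distinct modes have weight at least $c\,n^{1+a}$.

Let $\cD$ be a finite set of species, each located at a site. By a \emph{loop} we mean a map $V(\theta)=\sum_m V_me^{im\theta}$ from the circle to the unitary group of $\ell^2(\cD)$ such that
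\begin{equation}\label{eq:norm}
\|V\|_c:=\sum_m\|V_m\|\,e^{c|m|^a}<\infty
\end{equation}
for some $c>0$. These are the Gevrey maps of order $1/a$. The class contains bump functions and is stable under composition with real-analytic maps. The norm \eqref{eq:norm} is submultiplicative.

A loop acts on the one-particle space by multiplication. It is implemented on the Fock space by a unitary $\Gamma(V)$, unique up to a phase, which is even if $\det V$ has winding number zero \cite{pressley}. Suppose $V$ has \emph{range} $R$, that is, it only couples species at distance at most $R$. Then conjugation by $\Gamma(V)^{\pm1}$ enlarges supports by at most $R$. Indeed, this holds for the operators $c_p$, and hence for the von Neumann algebras they generate.

A loop is \emph{elementary} if it equals $e^{if(\theta)T}$, where $f$ is a real Gevrey function of order $1/a$ and $T$ is one of the matrices $e_{jj}$, $e_{jk}+e_{kj}$, $i(e_{jk}-e_{kj})$. Such a loop acts on at most two species.

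\begin{lemma}\label{lem:factor}
A loop whose determinant has winding number zero is a finite product of elementary loops.
\end{lemma}
\begin{proof}
The loop is null-homotopic. Approximate finitely many stages of a null-homotopy by trigonometric polynomials and take their polar parts. This writes the loop as a product of loops uniformly close to $1$. Near $1$ a unitary matrix is an ordered product $\prod_T e^{if_TT}$, whose coordinates $f_T$ are real-analytic functions of the matrix.
\end{proof}

\begin{lemma}\label{lem:tail}
If $\|V\|_c\le B$, then in the state $\Gamma(V)\Omega$ the weight of any species satisfies $\langle e^{cW/2}\rangle\le C$, with $C$ depending only on $B$ and $c$.
\end{lemma}
\begin{proof}
A mode $p>0$ is occupied with probability at most $\sum_{m>p}\|V_m\|^2\le B^2e^{-2cp^a}$. Let $W_+$ be the contribution of the modes $p>0$ to $W$. The state is quasi-free, so $\langle e^{cW_+}\rangle=\det(1+X)$ for a positive operator $X$ with
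\[
\operatorname{Tr}X\le\sum_{p>0}e^{c\lceil p^a\rceil}B^2e^{-2cp^a}<\infty .
\]
Now use $\det(1+X)\le e^{\operatorname{Tr}X}$. The modes $p<0$ are treated in the same way, and the Cauchy--Schwarz inequality combines the two bounds.
\end{proof}

\section{A strictly local model}\label{sec:model}

The model of this section is a version of the anomalous Floquet drive of \cite{rudner}, with time playing the role of the circle. It is an explicit example of the strictly local chiral states with infinite-dimensional sites found in \cite{jst}. Its advantage for us is that it is defined on every cell decomposition.

\subsection{The loop of a cell decomposition}

Let $\Sigma$ be a cell decomposition of the torus. Three permutations act on its oriented edges: the rotation $\sigma$ about the initial vertex, the reversal $\alpha$, and $\varphi=(\alpha\sigma)^{-1}$. Their cycles correspond to the vertices, edges and faces.

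For a permutation matrix $\pi$, let $\pi^t=\exp(t\log\pi)$, where the eigenvalues of $\log\pi$ lie in $i[0,2\pi)$. This matrix is block diagonal with respect to the cycles of $\pi$. Fix a Gevrey function $t(\theta)$ of order $1/a$ on $[0,2\pi]$, equal to $0$ near $0$ and to $1$ near $2\pi$. Since $\varphi\alpha\sigma=1$, the formula
\begin{equation}\label{eq:V}
V_\Sigma(\theta)=e^{-i\theta}\,\varphi^{t(\theta)}\alpha^{t(\theta)}\sigma^{t(\theta)}
\end{equation}
defines a loop, with one species for each oriented edge. We extend it by the identity to any further species.

A cycle of length $m$ contributes $i\pi(m-1)$ to the trace of the logarithm. So if $\Sigma$ has $v$ vertices, $e$ edges and $f$ faces, the winding number of $\det V_\Sigma$ is
\begin{equation}\label{eq:wind}
\tfrac12(6e-v-e-f)-2e=-\tfrac12(v-e+f)=0 .
\end{equation}

\subsection{Change of scale}

Let $\ell$ be a sufficiently large power of two, and let $L_k=2^k$. On the torus of side $\ell L_K$, let $\Sigma_k$ be the square decomposition with spacing $L_k$, for $0\le k\le K$. Let $\cD_k$ be its set of species. We write $V_{(k)}=V_{\Sigma_k}$ and $V_{(K+1)}=1$. Each species of $\cD_0$ is located at its initial vertex.

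\begin{lemma}\label{lem:rg}
One can identify $\cD_K\subset\dots\subset\cD_0$ in such a way that each species of $\cD_k$ lies within $CL_k$ of its vertex in $\Sigma_k$. Moreover, for each $k\le K$ there is a sequence of loops $V_{(k+1)}=U_0,U_1,\dots,U_J=V_{(k)}$ on $\cD_k$ with the following properties.
\begin{enumerate}
\item $J\le C$, and each $U_j$ has range at most $CL_k$ and satisfies $\|U_j\|_c\le C$.
\item $U_jU_{j-1}^{-1}$ is a direct sum of elementary loops from a fixed finite list, each of range at most $CL_k$.
\item No species is coupled by $U_j^{\pm1}$ to two different summands of $U_jU_{j-1}^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k<K$. In each square of $\Sigma_{k+1}$, delete three of the four interior edges of $\Sigma_k$ and contract the fourth. Then contract one half of each edge of $\Sigma_{k+1}$. The result is $\Sigma_{k+1}$, which identifies $\cD_{k+1}$ with a subset of $\cD_k$. Throughout the process, vertices have degree at most $4$ and faces have length at most $10$.

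A single deletion or contraction $\Sigma\to\Sigma'$ changes a bounded number of cycles of $\sigma,\alpha,\varphi$. Hence $V_\Sigma V_{\Sigma'}^{-1}$ is the identity except on a bounded number of species within $CL_k$ of the move. Up to relabeling, only finitely many such loops occur. By \eqref{eq:wind} and Lemma \ref{lem:factor}, each is a product of elementary loops.

Perform simultaneously the moves that differ by translations in $\ell L_{k+1}\ZZ^2$, and read the sequence backwards. Each intermediate loop is some $V_\Sigma$ multiplied by a direct sum of local loops. Its range in units of $L_k$ is therefore bounded independently of $\ell$, and property 3 holds for large $\ell$.

For $k=K$, the loop $V_{(K)}$ acts on $4\ell^2$ species. We apply Lemma \ref{lem:factor} and use one factor at a time.
\end{proof}

\subsection{The Chern number}\label{ssec:chern}

Let $P$ be the one-particle projection of $\Gamma(V_{(0)})\Omega$. It is translation invariant and has finite range. By \eqref{eq:norm}, it agrees with the vacuum projection on the modes $|p|>N$ up to an error that tends to zero in norm as $N\to\infty$. So for large $N$ the compression of $P$ to the modes $|p|\le N$ has spectrum near $\{0,1\}$.

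Let $P_N$ be the spectral projection of this compression near $1$. It has finitely many bands and an exponentially decaying kernel. Extended by the vacuum on the remaining modes, it converges to $P$ in norm.

The Chern number of $P_N$ is $\pm1$. To see this, regard $V_{(0)}$ as a map from the product of the Brillouin torus and the circle to $U(4)$. We use two standard facts.
\begin{itemize}
\item Up to sign, the Chern number of $P_N$ is that of the index bundle of the Toeplitz operators defined by $V_{(0)}$. It equals the degree $\frac1{24\pi^2}\int\operatorname{Tr}(V^{-1}dV)^3$ \cite{atiyah}.
\item Take any finite-range evolution on a half-plane that starts at $1$ and agrees with $V_{(0)}$ away from the boundary. Up to sign, the degree equals the flow of its endpoint along the boundary \cite{rudner,graf}.
\end{itemize}
Apply \eqref{eq:V} to the square decomposition of a half-plane, leaving out the rotation of the outer face. At $\theta=2\pi$ this evolution is the identity except for a shift by one step along the boundary. Its flow is $\pm1$.

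\section{The state}\label{sec:state}

\subsection{Truncated gates}

We use the following result \cite{lowchuang,gslw}. Let $A$ be a Hermitian matrix, and let $Q$ be a unitary with $b$ ancilla qubits such that $\langle0|Q|0\rangle=A/\lambda$. For $0<\delta<1/2$ there is a unitary circuit $Q'$ with $b+O(1)$ ancillas such that $\|\langle0|Q'|0\rangle-e^{iA}\|\le\delta$. It consists of
\begin{equation}\label{eq:qsp}
O\Big(1+\lambda+\frac{\log(1/\delta)}{\log(e+\log(1/\delta)/\lambda)}\Big)
\end{equation}
controlled applications of $Q^{\pm1}$, with $O(b)$ one- and two-qubit gates on the ancillas between them.

\begin{lemma}\label{lem:gate}
Let $G=\Gamma(e^{ifT})$ implement one of the elementary loops of Lemma \ref{lem:rg}, and let $\xi=\Gamma(U_{j-1})\Omega$ be the vector on which it acts. Let $E$ be large and $N=N(E)$. There are even unitaries $G^{(0)}$ and $G^{(1)}$, acting on the modes $|p|\le N$ of the two species and on $O(\log E)$ ancilla qubits initially in the state $|0\rangle$, such that
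\[
\|G^{(i)}\xi-G\xi\|\le Ce^{-cE},\qquad i=0,1 .
\]
The gate $G^{(1)}$ is Gaussian, conserves the particle number and does not act on the ancillas. The gate $G^{(0)}$ preserves the subspace in which both species lie in $R_E$. On this subspace it is a product of $O(N)$ controlled operators of the form \eqref{eq:select} below, with $O(\log E)$ gates on the ancillas between them.
\end{lemma}
\begin{proof}
The Fourier coefficients of $f$ satisfy $|f_m|\le Ce^{-c|m|^a}$. Let $H_m$ be the normal-ordered second quantization of $(f_me^{im\theta}+\mathrm{c.c.})T$ for $m\ge1$, and of $f_0T$ for $m=0$. It is $|f_m|$ times a sum of terms. Each term is either $\zeta c_u^*c_v+\mathrm{h.c.}$ with $|\zeta|=1$, or plus or minus the excitation number of a mode.

Let $W$ now denote the total weight of the two species. On a basis vector with $n$ excitations, at most $C(n+m+1)$ terms are non-zero, and each changes $W$ by at most $2m^a+2$. By the Schur test,
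\begin{equation}\label{eq:Hbound}
\|H_m\eta\|\le C|f_m|\,\|(W+m+1)\eta\|
\end{equation}
for all vectors $\eta$. The same bound holds if some terms are omitted.

Let $M=(E/10)^{1/a}$. We fix the phase of $G$ by writing $G=e^{i\sum_{m>M}H_m}\prod_{m\le M}e^{iH_m}$. Every vector that occurs along this evolution of $\xi$ has the form $\Gamma(U)\Omega$ with $\|U\|_c\le C$, so Lemma \ref{lem:tail} applies to it. By \eqref{eq:Hbound}, omitting the factor with $m>M$ causes an error of at most $Ce^{-cE}$.

For $m\le M$, consider two truncations $\hat H_m$ of $H_m$. The first is $\Pi H_m\Pi$, where $\Pi$ projects onto $R_E\otimes R_E$. The second omits all terms that contain a mode with $|p|>N$. In both cases $H_m-\hat H_m$ annihilates the vectors with $W\le E/2$. By Duhamel's formula, \eqref{eq:Hbound} and Lemma \ref{lem:tail}, replacing every $H_m$ by $\hat H_m$ causes a total error of at most $Ce^{-cE}$. The second truncation defines $G^{(1)}$.

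For the first truncation, write $\Pi H_m\Pi=|f_m|\sum_jh_j$, where the $h_j$ are the compressed terms. There are $O(N)$ of them, and we pad their number to a power of two with zeros. Each $h_j$ is Hermitian and has at most one non-zero entry in each row, of modulus one. Hence $h_j^2$ is a projection, and
\begin{equation}\label{eq:select}
\sum_{j,\pm}|j,\pm\rangle\langle j,\pm|\otimes\big(h_j\pm(1-h_j^2)\big)
\end{equation}
is a self-inverse unitary on $R_E\otimes R_E$ and the ancillas. After conjugation by Hadamard gates, its $\langle0|\cdot|0\rangle$ corner is $\Pi H_m\Pi/\lambda_m$, with $\lambda_m\le CN|f_m|$.

Apply \eqref{eq:qsp} with $\delta=e^{-E}$ for each $m\le M$, reusing the ancillas. Since each circuit is unitary, it differs from $e^{i\Pi H_m\Pi}$ by $O(\sqrt\delta)$ on vectors whose ancillas are in $|0\rangle$. The product of these circuits, extended by the identity on the range of $1-\Pi$, is $G^{(0)}$.

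It remains to count the applications of \eqref{eq:select}. We have $\sum_m\lambda_m=O(N)$. The last term of \eqref{eq:qsp} is always $O(E)$, and it is $O(Em^{-a})$ once $m^a\ge C\log E$. The total is
\[
O\big(N+E(\log E)^{1/a}+EN^{1-a}\big)=O(N),
\]
because $E=N^a$.
\end{proof}

\subsection{The circuit}\label{ssec:circuit}

Let $E_0$ be a large constant, to be fixed in Section \ref{ssec:phase}, and put
\[
E_k=E_0L_k^{6/5},\qquad N_k=N(E_k),\qquad\eps_k=Ce^{-cE_k}.
\]
Until $E_0$ is fixed, the constants do not depend on it.

The \emph{code} of a basis vector $|S\rangle\in R_E$ is the sorted list of the elements of $S$, padded with blanks to $n(E)$ slots of $O(\log E)$ qubits. It also includes one fermionic mode with occupation $|S|\bmod2$. The code of the empty set is the zero state.

Starting from the vacuum, we perform the following steps at the levels $k=K,K-1,\dots,0$. The first two steps are omitted for $k=K$.
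\begin{enumerate}
\item[(i)] For each species in $\cD_{k+1}$, take a fresh register for the codes of $R_{E_{k+1}}$. Exchange $|S\rangle|\emptyset\rangle$ and $|\emptyset\rangle|S\rangle$ whenever $E_k<W(S)\le E_{k+1}$. This defines an even unitary $G^{(0)}$ on the register and the modes $|p|\le N_{k+1}$, which we call the \emph{overflow gate}. Its counterpart is $G^{(1)}=1$.
\item[(ii)] For each species in $\cD_{k+1}$, swap the modes $N_k<|p|\le N_{k+1}$ with fresh modes in their vacuum. Here $G^{(0)}=G^{(1)}$.
\item[(iii)] Apply the gates of Lemma \ref{lem:rg} in order, each truncated by Lemma \ref{lem:gate} with $E=E_k$ and fresh ancillas.
\end{enumerate}
We call the fresh registers, modes and ancillas \emph{auxiliary}. In Section \ref{ssec:layout} those of a level-$k$ gate will be placed within $CL_k$ of the gate, with a bounded number per site. From now on $\Omega$ includes their initial product state.

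Each gate approximates an \emph{ideal gate} $G$ on an \emph{ideal vector} $\xi=\Gamma(U)\Omega$, with error at most $\eps_k$. In step (iii) this is Lemma \ref{lem:gate}. In steps (i) and (ii) the ideal gate is the identity, the ideal vector is $\Gamma(V_{(k+1)})\Omega$, and the estimate follows from Lemma \ref{lem:tail}. We divide steps (i) and (ii) into a bounded number of layers that satisfy property 3 of Lemma \ref{lem:rg}.

We interpolate between the two versions of each gate by
\[
G^{(s)}=G^{(0)}\exp\big(s\log(G^{(0)*}G^{(1)})\big),\qquad0\le s\le1,
\]
using the principal logarithm. Since $\|(\log u)\xi\|\le\frac\pi2\|(u-1)\xi\|$ for a unitary $u$, we have
\begin{equation}\label{eq:path}
\|G^{(s)}\xi-G\xi\|+\|\partial_sG^{(s)}\xi\|\le C\eps_k,\qquad\|\partial_sG^{(s)}\|\le\pi .
\end{equation}

Let $\Psi(s)$ be the output of the circuit with gates $G^{(s)}$. By induction and step (ii), after level $k$ all modes of the species with $|p|>N_k$ are exactly in their vacuum. Therefore
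\[
\Psi(s)=\psi(s)\otimes\vac .
\]
Here $\psi(s)$ is a vector of the finite system formed by the modes $|p|\le N_0$ and the auxiliary degrees of freedom, and $\vac$ is the vacuum of the remaining modes. The state of Theorem \ref{thm:main} is $\psi=\psi(0)$.

\subsection{Correlations and the Hamiltonian}

The truncated gates are close to the ideal ones only on particular vectors. The next lemma replaces their errors by gates that are close to the identity in norm.

\begin{lemma}\label{lem:errors}
Up to a phase independent of $s$, we have $\Psi(s)=\cU\Omega$ with
\[
\cU=\cE_K\cdots\cE_1\cE_0\,\Gamma(V_{(0)}).
\]
Each $\cE_k$ is a product of a bounded number of layers of commuting even unitaries $u$. Each $u$ has support of diameter at most $CL_k$ and satisfies
\[
\|u-1\|\le C\eps_k,\qquad\|\partial_su\|\le CL_k^2\eps_k .
\]
Any ball of radius $L_k$ meets the supports of a bounded number of them.
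\end{lemma}
\begin{proof}
Consider one layer at level $k$, with ideal input $\xi$ and ideal output $\xi'=\Gamma(U)\Omega$. For each gate of the layer put
\[
v=\Gamma(U)^*\,G^{(s)}G^*\,\Gamma(U).
\]
By property 3 of Lemma \ref{lem:rg}, these operators act on disjoint sets of tensor factors. By \eqref{eq:path}, each of them maps the vacuum $\omega$ of its factors to an even unit vector $\eta$ with $\|\eta-\omega\|+\|\partial_s\eta\|\le C\eps_k$.

Let $v'$ be the unitary polar part of
\[
|\eta\rangle\langle\omega|+(1-|\eta\rangle\langle\eta|)(1-|\omega\rangle\langle\omega|).
\]
It is even, acts on the same factors, maps $\omega$ to $\eta$, and satisfies $\|v'-1\|+\|\partial_sv'\|\le C\eps_k$. Thus the truncated layer maps $\xi$ to $\prod\Gamma(U)v'\Gamma(U)^*\,\xi'$, where the product runs over the gates of the layer.

Apply this identity to the layers in turn. Each time, move the small unitaries to the left through all later truncated layers. What remains on the right is the final ideal vector $\Gamma(V_{(0)})\Omega$. The later layers belong to levels $j\le k$, so they enlarge supports by at most $\sum_{j\le k}CL_j\le CL_k$. At most $CL_k^2$ of their gates affect a given small unitary. Together with \eqref{eq:path}, this gives the bound on $\partial_su$.
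\end{proof}

Let $A$ be supported in $X$. Given $r\ge C$, choose the largest $k\le K+1$ for which $\cU_k=\cE_{k-1}\cdots\cE_0\Gamma(V_{(0)})$ and its inverse are guaranteed by Lemma \ref{lem:errors} to enlarge supports by at most $r$. Then either $\cU_k=\cU$, or $L_k$ is comparable to $r$. For $j\ge k$, the $r$-neighborhood of $X$ meets at most $C|X|$ gates of $\cE_j$. Hence
\begin{equation}\label{eq:local}
\|\cU A\,\cU^*-\cU_kA\,\cU_k^*\|+\|\cU^*A\,\cU-\cU_k^*A\,\cU_k\|\le C|X|\,\|A\|\sum_{j\ge k}\eps_j\le C|X|\,\|A\|\,e^{-c\,r^{6/5}} .
\end{equation}
Since $\Omega$ is an even product state, \eqref{eq:local} proves part (b) of the theorem, for every $s$.

For part (c), let $q_x$ be the projection onto the orthogonal complement of the vacuum at the site $x$. Take $s=0$ and put
\[
h_x=\langle\vac|\,\cU q_x\,\cU^*|\vac\rangle .
\]
This is an operator on the finite system with $0\le h_x\le1$. By \eqref{eq:local} it is $Ce^{-c\,r^{6/5}}$-localized at $x$. Since $\cU^*(\psi\otimes\vac)$ is a multiple of $\Omega$, we have $h_x\psi=0$. Finally, $\sum_xq_x\ge1-|\Omega\rangle\langle\Omega|$ implies $\sum_xh_x\ge1-|\psi\rangle\langle\psi|$. This proves (c).

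\subsection{The phase}\label{ssec:phase}

We prove (d) in two steps, both within the finite system.

First we connect $\psi(0)$ to $\psi(1)$. We have $i\partial_s\Psi=F\Psi$ with $F=i(\partial_s\cU)\cU^*$. By the product rule, $F$ has one term for each gate of each $\cE_k$. This term is an operator of norm at most $CL_k^2\eps_k$ and diameter at most $CL_k$, conjugated by the later layers of $\cU$. The argument for \eqref{eq:local} applies to it.

Assign each term to a site in its support, with boundedly many terms of each level per site. Summing over $k$ shows that $F$ is a sum over sites of $Ce^{-cr}$-localized operators. Since $\Psi(s)=\psi(s)\otimes\vac$ for all $s$, we get
\[
i\partial_s\psi(s)=\langle\vac|F|\vac\rangle\,\psi(s).
\]
The generator on the right acts on the finite system and obeys the same bounds.

Next we connect $\psi(1)$ to a translation-invariant state. All gates $G^{(1)}$ are Gaussian and conserve the particle number. So $\psi(1)$ is a Slater determinant, stacked with qubits in the state $|0\rangle$.

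Let $P'$ be the one-particle projection of $\Psi(1)$, and extend $P$ by the vacuum on the auxiliary modes. By Lemma \ref{lem:errors}, each block of $P'-P$ between two sites has norm at most $C\sum_k\eps_k$. By (b), it also has norm at most $Ce^{-c\,r^{6/5}}$, where $r$ is the distance between the sites. The Schur test shows that $\|P'-P\|\to0$ as $E_0\to\infty$, uniformly in $K$.

We now fix $E_0$ so large that $P'$ is within $1/2$ of the projection $P_{N_0}$ of Section \ref{ssec:chern}, again extended by the vacuum. Let $\Phi$ be the state defined by $P_{N_0}$. Both projections restrict to the finite system, where they have exponentially decaying kernels.

The operators $(1-\tau)P'+\tau P_{N_0}$ have a uniform spectral gap around $1/2$. By the Combes--Thomas estimate, their spectral projections $P(\tau)$ above this gap and the generator $i[\partial_\tau P(\tau),P(\tau)]$ have exponentially decaying kernels. The second quantization of this generator carries $\psi(1)$ to $\Phi$ stacked with a product state. Concatenating the two evolutions and reversing them proves (d).

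All choices at a level $k<K$, including those of the next section, can be made periodic and independent of $K$. By \eqref{eq:local}, the levels above $k$ have an effect of order $\eps_k$ on local observables. So the states and the local terms of the two generators converge as $K\to\infty$, and (d) holds on $\ZZ^2$ in the limit. This gives the last assertion of the theorem.

\section{The tensor network}\label{sec:network}

It remains to prove (a) and to place the auxiliary degrees of freedom. We take $s=0$.

After step (i) at level $k$, every species lies exactly in $R_{E_k}$, and step (iii) preserves this property. Step (ii) therefore acts trivially, and its fresh modes remain in a product state. We may thus represent each species by its code at every stage of the circuit. At the end we decode $R_{E_0}$ into the modes $|p|\le N_0$, using a tensor of bounded size. The auxiliary registers and ancillas become physical legs of the network.

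\subsection{Networks for the gates}

\begin{lemma}\label{lem:area}
For large $k$, each gate $G^{(0)}$ of steps (i) and (iii) at level $k$, acting on codes, is a network of bounded load in a square of side $u_k=\lceil L_k^{0.99}\rceil$. Its input wires lie on distinct rows, and so do its output wires.
\end{lemma}
\begin{proof}
Let $E=E_k$, and write $\mathrm{pl}$ for any quantity bounded by a power of $\log E$.

Consider a matrix element of the controlled operator \eqref{eq:select}, for a given basis state of the ancillas. The term $h_j$ either leaves the two lists unchanged or toggles two known modes. Whether it acts depends on the occupations of these modes and on the weights of the lists. Its sign depends on the number of entries that precede these modes. Toggling two modes displaces the other entries of a sorted list by at most two slots.

The matrix element can therefore be computed by a machine that reads the input and output lists in parallel, one slot at a time. Its memory holds the ancilla bits, a bounded number of recent entries and a bounded number of running sums. This takes $O(\log E)$ bits, and each slot requires $\mathrm{pl}$ Boolean operations. At the end the machine returns one of a bounded number of complex numbers. It returns zero if the output is not the required valid code.

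Replace each Boolean operation by the indicator tensor of its graph, and attach the input and output bits by copy tensors. The part for one slot fits in a square of side $\mathrm{pl}$, and consecutive parts are joined by the memory wires. Contracting the internal wires gives exactly the desired matrix element.

To include the fermionic modes of the codes, the machine also computes the parities $p_1,p_2$ of the input lists and $p_1',p_2'$ of the output lists. These bits control a single even tensor $|p_1'p_2'\rangle\langle p_1p_2|$ on the two fermionic wires. We obtain a network in a rectangle of size $(n(E)\,\mathrm{pl})\times\mathrm{pl}$, with the inputs and outputs on the two long sides. The overflow gate is treated in the same way, since it only requires computing a weight and comparing lists.

By Lemma \ref{lem:gate}, a gate of step (iii) is a succession of $O(N(E))$ such rectangles, with $\mathrm{pl}$ gates on the ancillas between them. By \eqref{eq:sizes} it fits in a strip of width $w=E^{10/19}\,\mathrm{pl}$ and length $w'=E^{10/9}\,\mathrm{pl}$.

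Cut the strip into pieces of length $\sqrt{ww'}$, place them side by side in alternating directions, and join their ends by U-shaped bundles of wires. The result has bounded load and lies in a square of side
\[
O(\sqrt{ww'})=E^{140/171}\,\mathrm{pl}.
\]
Since $E=E_0L_k^{6/5}$, the side is at most $CL_k^{168/171}(\log L_k)^C$. As $168/171<0.99$, this is less than $u_k$ for large $k$.
\end{proof}

\subsection{Sharing the lattice between the scales}\label{ssec:layout}

A gate at level $k$ has $O(N_{k+1})=O(L_k^{4/3})$ auxiliary modes and qubits. Choose $k_0$ so that, for all $k\ge k_0$, this number is at most $u_k^2$ and Lemma \ref{lem:area} holds, and so that $\sum_{k\ge k_0}u_k/L_k\le1$.

For $k\ge k_0$, choose pairwise disjoint sets of integers $Z_k$, where $Z_k$ is $L_k$-periodic and has $u_k$ elements in each period. This is possible by induction. The earlier sets are also $L_k$-periodic, and they occupy at most $L_k\sum_{k_0\le j<k}u_j/L_j\le L_k-u_k$ residues.

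The rows and columns with coordinates in $Z_k$ form the \emph{grid of level $k$}. It is a stretched square lattice with a $u_k\times u_k$ block in each square of $\Sigma_k$. Every edge of the original lattice lies in the grid of at most one level, and every site is a vertex of at most one grid.

Place each gate of level $k$, together with its auxiliary degrees of freedom, in the block of a square of $\Sigma_k$ containing one of its species. Each block receives a bounded number of gates. The output of a gate is a bundle of at most $u_k$ wires. It must reach a gate of level $k$ or $k-1$ within distance $CL_k$. Let its wires follow their rows, turn into distinct columns of the target block, and turn again into the required rows of that block. Each edge of a grid is then used a bounded number of times.

The levels $k<k_0$ involve only tensors of bounded size, joined by bundles of bounded width and length. We add them to the network without further arrangement. The total load and the number of physical legs per site are bounded independently of $K$, and the contraction of the network is exactly $\psi$. This proves (a) and completes the proof of Theorem \ref{thm:main}.

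\begin{remark}
The exponent $6/5$ is not special. If $a$ is close to $1$, a gate with accuracy $e^{-cE}$ occupies an area close to $E^{3/2}$. The same proof then gives the decay $\exp(-c\,r^\beta)$ for every $\beta<4/3$.
\end{remark}

\end{document}
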